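\documentclass{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CM}{\mathbb{C}}
\newcommand{\NM}{\mathbb{N}}
\newcommand{\RM}{\mathbb{R}}
\newcommand{\TM}{\mathbb{T}}
\newcommand{\ZM}{\mathbb{Z}}
\newcommand{\FC}{\mathcal{F}}
\newcommand{\WC}{\mathcal{W}}
\newcommand{\gr}{\mathcal{G}r}
\newcommand{\mG}{\mathfrak{m}}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Dyn}{Dyn}

\title[Singularities in affine Grassmannians]
{Classification of the singularities of spherical Schubert varieties in affine Grassmannians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

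\begin{abstract}
Two dominant coweights $\lambda\geq\mu$ of a complex reductive group define a singularity, that of the Schubert variety $\ov{\gr}_\lambda$ along the orbit $\gr_\mu$ in the affine Grassmannian. We classify these singularities up to smooth equivalence, in all types and all codimensions. A complete invariant is the Dynkin diagram of the support of $\lambda-\mu$, labelled by the coordinates of $\lambda$ and $\mu$. This extends to arbitrary pairs the non-equivalences of minimal degenerations conjectured by Malkin, Ostrik and Vybornov and proved by Juteau. As an application, we find all smooth equivalences between singularities of nilpotent orbit closures in type $A$.
\end{abstract}

\maketitle

\section*{Introduction}

In \cite[Theorem 8.1]{Jut}, Juteau used decomposition numbers to separate some singularities of affine Grassmannians that rational intersection cohomology cannot tell apart: $a_n$ from $ac_n$, the three singularities $a_2$, $ac_2$, $ag_2$ from one another, and $c_2$ from $cg_2$. This settled a conjecture of Malkin, Ostrik and Vybornov \cite{MOV}. All of these singularities come from minimal degenerations, that is, from pairs of adjacent orbits.

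In this article, we treat arbitrary pairs of orbits $\gr_\mu\subset\ov{\gr}_\lambda$, for arbitrary reductive groups. By the Levi lemma of \cite{MOV}, the singularity of such a pair depends only on the Dynkin diagram of the support of $\lambda-\mu$, labelled by the coordinates of $\lambda$ and $\mu$. Our main result, Theorem \ref{th:main}, is the converse: \emph{two pairs have smoothly equivalent singularities if and only if their labelled diagrams are isomorphic}. There is no exception, even in small rank.

Much has been learned about these singularities since \cite{Jut}. Braverman and Finkelberg \cite{BF} related their transverse slices to zastava spaces, and Kamnitzer, Webster, Weekes and Yacobi \cite{KWWY} showed that the slices are symplectic singularities. The quasi-minimal singularities have been studied as Coulomb branches and as toric hyperk\"ahler varieties \cite{BGHSZ,Ber}, and Hu \cite{Hu} has studied the singularities of codimension four in type $A$. For a different family of symplectic singularities, the affine hypertoric varieties, a classification was obtained by Nagaoka \cite{Nag}. To our knowledge, the equivalence problem for arbitrary pairs of orbits was open even in type $A$.

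The first part of the article goes from diagrams to singularities. Section \ref{sec:slices} recalls the transverse slices and states the theorem. Section \ref{sec:coord} describes the Poisson bracket of a slice in coordinates which come from \cite{FKMM,GKLO,KWWY}. In Section \ref{sec:weights}, we find some of the torus weights of the cotangent space at the base point.

The second part reconstructs the diagram from the singularity. An equivalence is not assumed to respect any torus action or Poisson bracket, so the first task, in Section \ref{sec:torus}, is to replace it by an isomorphism which respects both. Here we use Moser's method, as Namikawa \cite{Nam} and the authors of \cite{XZG} did for their Darboux theorems. In Section \ref{sec:roots}, we read off the root system and $\mu$ from the cotangent weights. In Section \ref{sec:lambda}, we recover $\lambda-\mu$ when $\mu\neq0$, by counting eigenvalues of Hamiltonian derivations. Section \ref{sec:zero} handles $\mu=0$ by passing to the next stratum, and finishes the proof. Section \ref{sec:appl} contains the applications.

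\setcounter{tocdepth}{1}
\tableofcontents

\part{From diagrams to singularities}

\section{Transverse slices and labelled diagrams}
\label{sec:slices}

Let $G$ be a connected complex reductive group (it is the group called $G^\vee$ in \cite{Jut}). We fix a maximal torus $T$ and a Borel subgroup $B=TN$. Let $\Phi\supset\Phi^+$ be the roots and the positive roots, let $Q$ be the root lattice, and let $\alpha_i$, $i\in\Delta$, be the simple roots. We set $n_{ij}=\langle\alpha_i^\vee,\alpha_j\rangle$, and $\lambda_i=\langle\lambda,\alpha_i\rangle$ for a coweight $\lambda$. If $\lambda$ is dominant, $\gr_\lambda$ denotes the $G[[t]]$-orbit of $t^\lambda$ in $\gr=G((t))/G[[t]]$.

By a \emph{pair} we mean two dominant coweights $(\lambda,\mu)$ such that
\[
\lambda-\mu=\sum_{i\in\Delta}v_i\alpha_i^\vee,\qquad v_i\in\NM .
\]
Its \emph{height} is $\sum v_i$ and its \emph{support} is $I=\{i\mid v_i>0\}$. Its \emph{labelled diagram} $\Dyn(\lambda,\mu)$ is the Dynkin diagram of $I$, with the label $(\lambda_i,\mu_i)$ at the node $i$. An isomorphism of labelled diagrams is a bijection which preserves the Cartan integers $n_{ij}$ and the labels. Since Cartan matrices are invertible, we could equally use the labels $(v_i,\mu_i)$.

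Two pointed varieties are \emph{smoothly equivalent} if some third pointed variety has smooth pointed morphisms to both \cite{KP}. We write $\Sing(\lambda,\mu)$ for the class of $(\ov{\gr}_\lambda,t^\mu)$. Let $L^{<0}G$ be the kernel of the evaluation $G[t^{-1}]\to G$ at $t=\infty$. The transverse slice of the pair is
\[
S(\lambda,\mu)=\ov{\gr}_\lambda\cap L^{<0}G\cdot t^\mu ,
\]
with base point $o=t^\mu$. The first two facts below are standard, see \cite[\S2]{MOV} and \cite[\S2]{BF}. The third is a theorem of Evens and Mirkovi\'c \cite{EM}, with other proofs in \cite{MOV,Jut}.

\begin{proposition}
\label{prop:slices}
\begin{enumerate}
\item The slice $S(\lambda,\mu)$ is a normal irreducible affine variety of dimension $2\sum v_i$. Loop rotation contracts it to $o$, which is its only $T$-fixed point.
\item It is stratified by its intersections with the orbits $\gr_\nu$, for $\nu$ dominant with $\mu\leq\nu\leq\lambda$. The stratum of $\nu$ has closure $S(\nu,\mu)$, and the singularity of $S(\lambda,\mu)$ at any of its points is $\Sing(\lambda,\nu)$.
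\item The smooth locus of $S(\lambda,\mu)$ is the stratum of $\lambda$.
\end{enumerate}
\end{proposition}

\begin{lemma}[Malkin--Ostrik--Vybornov]
\label{lem:levi}
Up to isomorphism, the pointed variety $S(\lambda,\mu)$ depends only on $\Dyn(\lambda,\mu)$. It is the product of the slices attached to the connected components of this diagram.
\end{lemma}

\begin{proof}
We recall the argument of \cite[\S3]{MOV}. The slice for the Levi subgroup $L_I$ is a closed subvariety of $S(\lambda,\mu)$ of the same dimension, so the two are equal. The slice does not change when $L_I$ is replaced by its adjoint group, which is a product of simple groups.
\end{proof}

\begin{theorem}
\label{th:main}
Let $(\lambda,\mu)$ and $(\lambda',\mu')$ be pairs for connected complex reductive groups $G$ and $G'$. The following are equivalent:
\begin{enumerate}
\item $\Sing(\lambda,\mu)=\Sing(\lambda',\mu')$;
\item the pointed varieties $S(\lambda,\mu)$ and $S(\lambda',\mu')$ are isomorphic;
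\item the labelled diagrams $\Dyn(\lambda,\mu)$ and $\Dyn(\lambda',\mu')$ are isomorphic.
\end{enumerate}
\end{theorem}

We have just seen that (3) implies (2) and that (2) implies (1). The proof that (1) implies (3) ends in Section \ref{sec:zero}. We call a pair \emph{reduced} if $G$ is adjoint and $I=\Delta\neq\emptyset$. By Lemma \ref{lem:levi}, any pair with $\lambda\neq\mu$ can be replaced by a reduced one without changing its singularity or its diagram. \emph{In Sections \ref{sec:coord} to \ref{sec:lambda}, all pairs are reduced.}

\section{Coordinates on a slice}
\label{sec:coord}

The results of this section are essentially known \cite{FKMM,GKLO,BF,KWWY}. We derive them in the form we need.

After applying an automorphism of $G$ which inverts $T$, the slice becomes
\[
X=\ov{G[[t]]\,t^{-\lambda}}\cap L^{<0}G\cdot t^{-\mu},
\]
with base point $o=t^{-\mu}$ and strata $X_\nu$. In this form it is the slice attached to $(-w_0\lambda,-w_0\mu)$ in \cite{KWWY}. For $\alpha\in\Phi^+$, choose root vectors $e_\alpha,f_\alpha\in\mathfrak g$ with $[e_\alpha,f_\alpha]=\alpha^\vee$, and write $e_i,f_i$ for the simple ones. Let $G_1$ be the kernel of $G[[t^{-1}]]\to G$. Then $X$ is a closed subvariety of the orbit
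\[
\WC=G_1\cdot t^{-\mu}\simeq G_1/U
\]
in $G((t^{-1}))/G[t]$. The stabilizer $U$ is unipotent, and its Lie algebra is spanned by the $e_\alpha t^{-s}$ with $\alpha\in\Phi^+$ and $1\leq s\leq\langle\mu,\alpha\rangle$. The group $B$ and the Levi subgroup $L=Z_G(\mu)$ fix $o$, so they act on $X$, through conjugation on $G_1$.

Let $\Omega\in\mathfrak g\otimes\mathfrak g$ be the Casimir tensor of a non-degenerate invariant form, and set $k_i=(\alpha_i,\alpha_i)/2\neq0$. We use the following result of \cite[\S2]{KWWY}; see in particular Theorem 2.5, which is attributed there to Mirkovi\'c, and Proposition 2.13.

\begin{theorem}[Kamnitzer--Webster--Weekes--Yacobi]
\label{th:poisson}
There is a Poisson bracket on $\CM[G_1]$ given on matrix coefficients by
\begin{equation}
\label{eq:bracket}
(t-u)\,\{g(t)\overset{\otimes}{,}g(u)\}=[\,g(t)\otimes g(u),\Omega\,].
\end{equation}
The ring $\CM[\WC]$ is a Poisson subalgebra of $\CM[G_1]$, and $\CM[X]$ is a Poisson quotient of $\CM[\WC]$. The symplectic leaves of $X$ are the strata $X_\nu$.
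\end{theorem}

Since $\Omega$ is invariant, $L$ acts on $X$ by Poisson automorphisms.

Let $V_i$ be the fundamental $\mathfrak g$-module of highest weight $\varpi_i$. Let $\xi_i$ be a highest weight vector, and $\xi_i^*$ the linear form of opposite weight with $\langle\xi_i^*,\xi_i\rangle=1$. If $gt^{-\mu}\in X$, the bound on pole orders in a Schubert variety \cite[Proposition 2.4]{KWWY} gives
\begin{equation}
\label{eq:poles}
t^{v_i}g\,\xi_i\in V_i[t],\qquad t^{v_i+\mu_i}g\,f_i\xi_i\in V_i[t].
\end{equation}

Let $\tilde G$ be the simply connected cover of $G$. We identify $\tilde G/N$ with the orbit of $(\xi_i)_i$ in $\bigoplus V_i$. The \emph{zastava space} $Z$ consists of the tuples of polynomials $P_i\in V_i[t]$, with leading terms $t^{v_i}\xi_i$, which map the affine line into the closure of $\tilde G/N$. It is irreducible, and the tuples which map into $\tilde G/N$ form a dense open subset $Z^\circ$ \cite[\S2.1]{BF}. The next lemma is a weak form of \cite[Theorem 2.8]{BF}.

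\begin{lemma}
\label{lem:dominant}
The morphism $X\to Z$, $gt^{-\mu}\mapsto(t^{v_i}g\,\xi_i)_i$, is dominant.
\end{lemma}

\begin{proof}
Let $(P_i)\in Z^\circ$. Since $N$-torsors on the affine line are trivial, there is $h\in\tilde G[t]$ with $P_i=h\xi_i$ for all $i$. The condition on leading terms gives $g\in G_1$ with $t^{-v_i}P_i=g\xi_i$ for all $i$. Hence $ht^{\mu-\lambda}=gn$ with $n\in N((t^{-1}))$. Write $n=n_1n_2$ with $n_1\in N((t^{-1}))\cap G_1$ and $n_2\in N[t]$. As $n_2$ fixes $o$, the point $ht^{-\lambda}=gn_1\cdot o$ lies in $X$. Its image is $(P_i)$.
\end{proof}

For $g\in G_1$, consider the power series in $t^{-1}$
\[
A_i=\langle\xi_i^*,g\xi_i\rangle,\quad
B_i=\langle\xi_i^*,e_ig\xi_i\rangle,\quad
C_i=\langle\xi_i^*,gf_i\xi_i\rangle,\quad
D_i=\langle\xi_i^*,e_igf_i\xi_i\rangle .
\]
They satisfy the classical identity
\begin{equation}
\label{eq:det}
A_iD_i-B_iC_i=\prod_{l\neq i}A_l^{-n_{li}},
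\end{equation}
because $\xi_i\wedge f_i\xi_i$ is a highest weight vector of weight $2\varpi_i-\alpha_i=-\sum_{l\neq i}n_{li}\varpi_l$.

Right multiplication by $U$ fixes $A_i$ and $B_i$, and adds to $C_i/A_i$ a linear combination of $t^{-1},\dots,t^{-\mu_i}$. So we get functions on $\WC$, and hence on $X$, by setting
\[
E_i=[t^{-1}]\,B_i/A_i,\qquad F_i=[t^{-\mu_i-1}]\,C_i/A_i ,
\]
where $[t^{-s}]$ denotes the coefficient of $t^{-s}$. On $X$, the series
\[
a_i=t^{v_i}A_i,\qquad b_i=t^{v_i}B_i,\qquad c_i=t^{v_i+\mu_i}C_i
\]
are polynomials in $t$, by \eqref{eq:poles}. The first is monic of degree $v_i$, and the last is well defined modulo the first.

The bracket extends uniquely to an algebraic closure $K$ of $\CM(X)$. Let $x_{ip}\in K$, for $1\leq p\leq v_i$, be the roots of $a_i$. For any monic polynomials $q_i$ of degrees $v_i$, the tuple $(q_i\xi_i)_i$ lies in $Z$. So Lemma \ref{lem:dominant} shows that \emph{the $x_{ip}$ are algebraically independent}. We write $\dot a_i=da_i/dt$ and set
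\[
y_{ip}=b_i(x_{ip})/\dot a_i(x_{ip}),\qquad z_{ip}=c_i(x_{ip})/\dot a_i(x_{ip}).
\]

\begin{proposition}
\label{prop:coord}
The following identities hold in $K$:
\begin{gather}
E_i=\sum_p y_{ip},\qquad F_i=\sum_p z_{ip},\label{eq:sum}\\
y_{ip}z_{ip}=-\,x_{ip}^{\lambda_i}\,\dot a_i(x_{ip})^{-2}\prod_{l\neq i}a_l(x_{ip})^{-n_{li}},\label{eq:yz}\\
\{x_{ip},y_{ip}\}=-k_iy_{ip},\qquad\{x_{ip},z_{ip}\}=k_iz_{ip},\label{eq:xy}\\
\{E_i,F_i\}=-k_i\,[t^{-\mu_i-1}]\prod_{l\in\Delta}A_l^{-n_{li}}.\label{eq:EF}
\end{gather}
Moreover, $x_{ip}$ Poisson commutes with all the $x_{jq}$, and with $y_{jq}$ and $z_{jq}$ for $(j,q)\neq(i,p)$. The elements $y_{ip}$, $z_{ip}$, $E_i$ and $F_i$ are non-zero.
\end{proposition}

\begin{proof}
The functions $E_i$ and $F_i$ are the sums of the residues of $b_i/a_i$ and $c_i/a_i$, which is \eqref{eq:sum}. To get \eqref{eq:yz}, multiply \eqref{eq:det} by $t^{2v_i+\mu_i}$, use $\lambda_i=\mu_i+\sum_lv_ln_{li}$, and evaluate at $t=x_{ip}$. In particular, $y_{ip}$ and $z_{ip}$ are non-zero.

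The tensor $\Omega$ acts by $(\varpi_i,\varpi_j)$ on $\xi_i\otimes\xi_j$ and on $\xi_i^*\otimes\xi_j^*$. Also, $(\varpi_i,\alpha_j)=\delta_{ij}k_i$ and
\[
(\xi_i^*\otimes\xi_j^*e_j)\,\Omega=(\varpi_i,\varpi_j-\alpha_j)\,\xi_i^*\otimes\xi_j^*e_j+\delta_{ij}k_i\,\xi_i^*e_i\otimes\xi_i^* .
\]
Hence \eqref{eq:bracket} gives $\{a_i(t),a_j(u)\}=0$ and
\[
(t-u)\{a_i(t),b_j(u)\}=\delta_{ij}k_i\bigl(a_i(t)b_i(u)-b_i(t)a_i(u)\bigr).
\]
So the $x_{ip}$ Poisson commute. Evaluating at $t=x_{ip}$, we find
\[
\{x_{ip},\,b_j(u)/a_j(u)\}=-\delta_{ij}k_i\,y_{ip}/(u-x_{ip}).
\]
As $b_j(u)/a_j(u)=\sum_qy_{jq}/(u-x_{jq})$, this gives the brackets $\{x_{ip},y_{jq}\}$. The brackets $\{x_{ip},z_{jq}\}$ then follow from \eqref{eq:yz}. In particular $E_i$ and $F_i$ do not commute with $x_{i1}$, so they are non-zero.

Finally, we compute in $\CM[G_1]$, where $E_i=[t^{-1}]B_i$. Taking the coefficient of $t^0$ in \eqref{eq:bracket} gives $\{E_i,g\}=k_i(ge_i-e_ig)$. Thus $\{E_i,A_i\}=-k_iB_i$ and $\{E_i,C_i\}=k_i(A_i-D_i)$. By \eqref{eq:det},
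\[
\{E_i,C_i/A_i\}=k_i\Bigl(1-\prod_{l\in\Delta}A_l^{-n_{li}}\Bigr),
\]
and \eqref{eq:EF} follows.
\end{proof}

\section{Cotangent weights}
\label{sec:weights}

The torus $\TM=T\times\CM^*$ acts on $X$, the second factor by loop rotation. We write its character lattice as $Q\oplus\ZM\delta$, with signs chosen so that the coefficient of $f_\alpha t^{-s}$ in $\log g$ has weight $\alpha+s\delta$. The coefficient of $\delta$ defines a grading of $\CM[X]$, and the ideal $\mG$ of $o$ is the part of positive degree. The bracket has weight $-\delta$.

Let $\Lambda$ be the set of weights of $\TM$ in $\mG/\mG^2$, and let $\Psi\subset Q$ be the set of non-zero weights of $T$ in $\mG/\mG^2$. We set $\Delta_0=\{i\mid\mu_i=0\}$, and we denote by $\Phi_0$ and $W_0$ the root system and the Weyl group of $L$.

\begin{lemma}
\label{lem:upper}
Every element of $\Lambda$ has the form $\gamma+s\delta$, with $\gamma\in\Phi\cup\{0\}$ and
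\[
s\geq s(\gamma):=1+\max(0,-\langle\mu,\gamma\rangle).
\]
The weight space $\CM[X]_{\gamma+s(\gamma)\delta}$ embeds in $\mG/\mG^2$. Moreover,
\[
\dim\CM[X]_\delta\leq\dim T,\qquad
\CM[X]_{\alpha_i+\delta}=\CM E_i,\qquad
\CM[X]_{-\alpha_i+(\mu_i+1)\delta}=\CM F_i .
\]
\end{lemma}

\begin{proof}
The space $\mG/\mG^2$ is a quotient of the cotangent space of $G_1/U$. The latter has the stated weights, with multiplicity $1$ if $\gamma\neq0$ and $\dim T$ if $\gamma=0$. The function $s(\gamma)-1$ is subadditive on $Q$, so any weight $\gamma+s\delta$ of $\mG^2$ has $s>s(\gamma)$. This gives the embedding. The last assertions follow, since $E_i$ and $F_i$ are non-zero.
\end{proof}

Thus $\Psi\subset\Phi$. We will not need to determine $\Psi$ exactly, as the following roots are enough.

\begin{lemma}
\label{lem:lower}
The set $\Psi$ contains
\begin{enumerate}
\item the root $\sum_{i\in J}\alpha_i$, for every non-empty connected $J\subset\Delta$;
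\item the root $\alpha_j-n_{ij}\alpha_i$, for all $i\neq j$;
\item all of $\Phi_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The coefficient of $t^{-1}$ in $\log g$ defines a $B$-equivariant map $X\to\mathfrak g/\mathfrak b$. The span of its image is a $B$-submodule, with basis $(f_\alpha)_{\alpha\in\Sigma}$ for some $\Sigma\subset\Phi^+$. By Lemma \ref{lem:upper}, we have $\Sigma\subset\Psi$. Two positive roots $\beta\leq\alpha$ are joined by a chain of roots with simple differences, so $\alpha\in\Sigma$ implies $\beta\in\Sigma$.

We claim that $\Sigma$ contains every $\alpha\in\Phi^+$ with $\alpha^\vee\leq\lambda-\mu$. Indeed, in that case $f_\alpha^n\xi_i=0$ for $n>v_i$, so the polynomials $P_i=t^{v_i}\exp(t^{-1}f_\alpha)\xi_i$ define a point of $Z$. Take $i$ in the support of $\alpha$. At this point, the coefficient of $t^{v_i-1}$ in $P_i$ has a non-zero component of weight $\varpi_i-\alpha$. By Lemma \ref{lem:dominant}, the same holds at some point in the image of $X$, which proves the claim.

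For $J$ connected, $\sum_{i\in J}\alpha_i^\vee$ is the coroot of a root $\alpha$ with support $J$. Since all the $v_i$ are positive, $\alpha\in\Sigma$. As $\sum_{i\in J}\alpha_i\leq\alpha$, we get (1). Part (2) is a case of (1) unless $n_{ij}\leq-2$. Then $n_{ji}=-1$, so $\alpha_j-n_{ij}\alpha_i=s_i(\alpha_j)$ has coroot $\alpha_i^\vee+\alpha_j^\vee$, and the claim applies. Finally, $\Psi$ is stable under $W_0$ and contains the simple roots, which gives (3).
\end{proof}

\part{From singularities to diagrams}

\section{Recovering the torus action}
\label{sec:torus}

In this section and the next two, $(\lambda,\mu)$ and $(\lambda',\mu')$ are reduced pairs such that $\Sing(\lambda,\mu)=\Sing(\lambda',\mu')$. Objects attached to the second pair carry a prime.

Let $\omega$ be the symplectic form on the smooth locus $X_\lambda$, and let $\mathsf e$ be the Euler vector field of the grading. The form $\omega$ is closed of degree $1$, so $\omega=d(\iota_{\mathsf e}\omega)$.

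\begin{lemma}
\label{lem:fields}
Every holomorphic vector field on the germ $(X,o)$ vanishes at $o$.
\end{lemma}

\begin{proof}
Choose a saturated chain of dominant coweights $\lambda=\nu_0>\dots>\nu_m=\mu$. By Proposition \ref{prop:slices}, the germ of $\ov{X}_{\nu_{k+1}}$ at $o$ is normal, and it is an irreducible component of the singular locus of $\ov{X}_{\nu_k}$. A local flow which preserves a germ preserves each component of its singular locus. So the flow of the vector field preserves all the $\ov{X}_{\nu_k}$, and the last of these is $\{o\}$.
\end{proof}

The first step of the next proof is a classical cancellation argument. The second is a special case of the Darboux theorem \cite[Theorem A.1]{XZG}; see \cite{Nam} for an earlier graded version. We include both for completeness.

\begin{lemma}
\label{lem:darboux}
There is an isomorphism of analytic germs $(X,o)\simeq(X',o')$ which preserves the Poisson brackets.
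\end{lemma}

\begin{proof}
Smooth equivalence gives an isomorphism of germs $X\times\CM^a\simeq X'\times\CM^b$. By Lemma \ref{lem:fields}, the values at the origin of the vector fields on $X\times\CM^a$ form the subspace $0\oplus\CM^a$ of the Zariski tangent space, and likewise for $X'\times\CM^b$. So $a=b$, and the composite
\[
X\hookrightarrow X\times\CM^a\simeq X'\times\CM^a\to X'
\]
is bijective on tangent spaces. It is therefore a closed embedding of germs. The two germs are reduced, irreducible and of the same dimension, so it is an isomorphism. We use it to identify them.

Both symplectic forms are exact. So $\omega'-\omega=d\eta$ on the smooth locus of a neighbourhood $Y$ of $o$. For $s\in\CM$, set $\omega_s=\omega+s\,d\eta$ and write $\omega_s^n=\pi_s\,\omega^n$, where $2n=\dim X$. By normality, $\pi_s$ is a polynomial in $s$ whose coefficients are holomorphic on $Y$. We have $\pi_0=1$. Also $\pi_1(o)\neq0$, because $1/\pi_1$ extends to $Y$ as well. Choose a smooth path from $0$ to $1$ in $\CM$ avoiding the finitely many zeros of $s\mapsto\pi_s(o)$. After shrinking $Y$, the form $\omega_s$ is non-degenerate for all $s$ near this path.

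The equation $\iota_{\zeta_s}\omega_s=-\eta$ now defines a vector field $\zeta_s$ on the smooth locus, holomorphic in $s$. It extends to $Y$ by normality, and it vanishes at $o$ by Lemma \ref{lem:fields}. So it can be integrated along the whole path to automorphisms $\psi_s$ of the germ $(X,o)$. The derivative of $\psi_s^*\omega_s$ with respect to $s$ is $\psi_s^*(d\eta+d\iota_{\zeta_s}\omega_s)=0$. Hence $\psi_1^*\omega'=\omega$.
\end{proof}

\begin{proposition}
\label{prop:torus}
There are a Poisson isomorphism $\theta:\CM[X]\to\CM[X']$ and a lattice isomorphism $\phi:Q\oplus\ZM\delta\to Q'\oplus\ZM\delta$ such that $\phi(\delta)=\delta$ and $\theta(\CM[X]_\chi)=\CM[X']_{\phi(\chi)}$ for every weight $\chi$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:darboux}, we may identify the two completed local rings with a single Poisson algebra $R$. The powers of its maximal ideal $\hat\mG$ are Poisson ideals, by Lemma \ref{lem:fields}. For $n\geq2$, let $H_n$ be the linear algebraic group of couples $(\sigma,c)$, where $\sigma$ is an algebra automorphism of $R/\hat\mG^n$, $c\in\CM^*$, and $\{\sigma f,\sigma h\}=c\,\sigma\{f,h\}$ for all $f,h$. The images of $H_m$ in $H_n$ stabilize, for large $m$, to a closed subgroup $\Gamma_n$. The maps $\Gamma_{n+1}\to\Gamma_n$ are surjective with unipotent kernel. The tori $\TM$ and $\TM'$ map compatibly to all the $\Gamma_n$, with $c=\delta$. These maps are injective, because $\alpha_i+\delta\in\Lambda$ for all $i$, and similarly for $\Lambda'$.

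We construct by induction compatible maximal tori $M_n\subset\Gamma_n$ containing $\TM$, and compatible elements $\sigma_n\in\Gamma_n$ with $\sigma_n\TM'\sigma_n^{-1}\subset M_n$. For $n=2$, this is the conjugacy of maximal tori. Given $M_n$ and $\sigma_n$, the preimage of $M_n$ in $\Gamma_{n+1}$ is connected and solvable. Let $M_{n+1}$ be a maximal torus of this preimage containing $\TM$. It maps isomorphically onto $M_n$. Any lift of $\sigma_n$ conjugates $\TM'$ into the preimage. Multiplying the lift by a suitable element of the unipotent kernel, we obtain $\sigma_{n+1}$.

In the limit, we get a torus $M\supset\TM$ acting on $R$, and an element $\sigma$ of $\varprojlim\Gamma_n$ with $\sigma\TM'\sigma^{-1}\subset M$. Multiplying $\sigma$ on the left by a loop rotation, we may assume that $c(\sigma)=1$.

We claim that $M=\TM$. As $M$ commutes with loop rotation, it preserves each graded piece of $\CM[X]\subset R$, so it acts on $X$. The Lie algebra of the kernel of $c:M\to\CM^*$ acts faithfully, by $\TM$-invariant vector fields $\zeta$ which preserve $\omega$. For such a field, $\iota_\zeta\omega$ is closed of weight $\delta$, so it is the differential of $\iota_{\mathsf e}\iota_\zeta\omega$. By normality, this function lies in $\CM[X]_\delta$, and it determines $\zeta$. Lemma \ref{lem:upper} now gives $\dim M\leq\dim T+1$, which proves the claim.

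Thus $\sigma\TM'\sigma^{-1}\subset\TM$. By symmetry the two tori have the same dimension, so this is an equality. Conjugation preserves the character $c$, hence $\delta$. Finally, $\CM[X]$ and $\CM[X']$ are the sums of the weight spaces of $\TM$ and $\TM'$ in $R$. So we can take $\theta=\sigma^{-1}$.
\end{proof}

\begin{remark}
The Poisson structure cannot be left out of this argument. For the singularity $c_n=\CM^{2n}/\{\pm1\}$, the torus $\TM$ has dimension $n+1$, while a torus of dimension $2n$ acts faithfully on the germ.
\end{remark}

\section{Recovering the root system}
\label{sec:roots}

Let $\varphi:Q\to Q'$ be the isomorphism induced by $\phi$ modulo $\delta$. We have $\phi(\Lambda)=\Lambda'$ and $\varphi(\Psi)=\Psi'\subset\Phi'$.

\begin{lemma}
\label{lem:components}
There is a bijection between the connected components of $\Dyn(\lambda,\mu)$ and those of $\Dyn(\lambda',\mu')$ such that corresponding components have isomorphic pointed slices.
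\end{lemma}

\begin{proof}
If $i$ and $j$ are adjacent, then $\varphi(\alpha_i)$, $\varphi(\alpha_j)$ and their sum are roots, by Lemma \ref{lem:lower}. So they lie in the same component of $\Phi'$. Thus $\varphi$ maps the root lattice of each component of $\Phi$ into that of a component of $\Phi'$. The same is true of $\varphi^{-1}$, so $\varphi$ matches these sublattices bijectively. By Proposition \ref{prop:slices}(1), the factor of $X$ attached to a component is the fixed locus of the subtorus of $T$ which annihilates its root lattice. So $\theta$ matches the factors.
\end{proof}

\begin{proposition}
\label{prop:roots}
Assume that $\Phi$ and $\Phi'$ are irreducible. One can choose $\theta$, and identify $\Delta$ with $\Delta'$, in such a way that $n_{ij}=n'_{ij}$ and $\mu_i=\mu'_i$ for all $i,j$, and that $\theta$ maps the two lines $\CM E_i$, $\CM F_i$ to the two lines $\CM E'_i$, $\CM F'_i$, in some order.
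\end{proposition}

\begin{proof}
Let $\mathcal C$ be the real convex cone generated by $\delta$ and $\Lambda-\delta$. Then $\phi(\mathcal C)=\mathcal C'$. By Lemma \ref{lem:upper}, $\mathcal C$ is generated by $\delta$, the $\alpha_i$ and the $\mu_i\delta-\alpha_i$, so that
\[
\mathcal C=\Bigl\{\sum_i r_i\alpha_i+s\delta\ \Big|\ 2s+\sum_i\mu_ir_i\geq\sum_i\mu_i|r_i|\Bigr\}.
\]
The largest linear subspace of $\mathcal C$ is $\RM\Phi_0$, and $\Psi\cap\RM\Phi_0=\Phi_0$ by Lemma \ref{lem:lower}(3). Hence $\varphi(\Phi_0)=\Phi'_0$. In particular, $\mu=0$ if and only if $\mu'=0$.

Suppose that $\mu\neq0$. Then $\mathcal C/\RM\Phi_0$ is a cone over a cross-polytope. Its extremal rays are spanned by the $\alpha_j$ and the $\mu_j\delta-\alpha_j$, for $j\notin\Delta_0$. Modulo $\delta$, these become the rays through $\pm\bar\alpha_j$, where the classes $\bar\alpha_j$ form a basis of $Q/\ZM\Phi_0$. So there are a bijection $j\mapsto j'$ from $\Delta\setminus\Delta_0$ to $\Delta'\setminus\Delta'_0$, and signs $\varepsilon_j$, such that
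\[
\varphi(\bar\alpha_j)=\varepsilon_j\,\bar\alpha'_{j'} .
\]
Let $j,l\notin\Delta_0$ be the ends of a path $J$ whose interior lies in $\Delta_0$. By Lemma \ref{lem:lower}(1), $\varphi(\sum_{i\in J}\alpha_i)$ is a root. Its class is $\varepsilon_j\bar\alpha'_{j'}+\varepsilon_l\bar\alpha'_{l'}$, so $\varepsilon_j=\varepsilon_l$. Since $\Delta$ is connected, all the signs have a common value $\varepsilon$. If $\mu=0$, we set $\varepsilon=1$.

The set $\varepsilon\varphi(\Phi_0\cap\Phi^+)$ is a positive system in $\Phi'_0$. The elements of $W'_0$ are induced by Poisson automorphisms of $X'$ which commute with loop rotation, and they act trivially on $Q'/\ZM\Phi'_0$. Composing $\theta$ with one of them, we may assume that this positive system is the standard one. Then $\varepsilon\varphi$ sends every simple root to a positive root, and so does its inverse. Hence $\varepsilon\varphi$ is an isomorphism between the monoids generated by the simple roots, and we can identify $\Delta$ with $\Delta'$ so that $\varphi(\alpha_i)=\varepsilon\alpha'_i$.

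For $i\neq j$, Lemma \ref{lem:lower}(2) shows that $\alpha'_j-n_{ij}\alpha'_i$ is a root. So $-n_{ij}\leq-n'_{ij}$, and equality holds by symmetry.

By Lemma \ref{lem:upper}, the elements of $\Lambda$ of least degree above $\alpha_i$ and $-\alpha_i$ are $\alpha_i+\delta$ and $-\alpha_i+(\mu_i+1)\delta$. Since $\phi$ fixes $\delta$, it sends them to the two corresponding elements of $\Lambda'$, in some order. Their sum is $(\mu_i+2)\delta$, so $\mu_i=\mu'_i$. Their weight spaces are $\CM E_i$ and $\CM F_i$, which gives the last assertion.
\end{proof}

\section{Recovering the highest coweight}
\label{sec:lambda}

It remains to find the integers $v_i$. The idea is that \eqref{eq:sum} decomposes $E_i$ into $v_i$ eigenvectors of a suitable Hamiltonian derivation. We have to produce such a derivation from the $E_j$ and $F_j$ alone.

Let $\FC\subset K$ be the field of rational functions in all the $x_{ip}$. We say that $f\in\FC$ \emph{separates} the node $i$ if the derivatives $\partial f/\partial x_{ip}$, for $1\leq p\leq v_i$, are pairwise distinct.

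\begin{lemma}
\label{lem:separate}
\begin{enumerate}
\item If $\mu_j>0$, then $\{E_j,F_j\}$ lies in $\FC$ and separates $j$.
\item The product $\Pi_i=\prod_py_{ip}z_{ip}$ lies in $\FC$ and separates every neighbour of $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $A_l=\prod_p(1-x_{lp}/t)$. Set $H=\prod_lA_l^{-n_{lj}}$ and $h=[t^{-\mu_j-1}]H$. By \eqref{eq:EF}, $\{E_j,F_j\}=-k_jh$. For $p\neq q$, we find
\[
\frac{\partial h}{\partial x_{jp}}-\frac{\partial h}{\partial x_{jq}}
=2(x_{jp}-x_{jq})\,[t^{-\mu_j-1}]\,\frac{H}{(t-x_{jp})(t-x_{jq})} .
\]
If we set $x_{jp}=1$ and all the other variables equal to $0$, this becomes
\[
2\,[t^{-\mu_j-1}]\,t^{-2}(1-t^{-1})^{-3}=\mu_j(\mu_j+1)\neq0 .
\]
This proves (1). By \eqref{eq:yz}, $\Pi_i$ is a non-zero element of $\FC$, and for $l\neq i$ we have
\[
\frac1{\Pi_i}\,\frac{\partial\Pi_i}{\partial x_{lq}}=-n_{li}\sum_{p=1}^{v_i}\frac1{x_{lq}-x_{ip}} .
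\]
If $n_{li}\neq0$, these functions are distinct for distinct $q$, because $v_i\geq1$.
\end{proof}

\begin{theorem}
\label{th:nonzero}
If $\Phi$ and $\Phi'$ are irreducible and $\mu\neq0$, then $\Dyn(\lambda,\mu)$ is isomorphic to $\Dyn(\lambda',\mu')$.
\end{theorem}

\begin{proof}
Choose $\theta$ as in Proposition \ref{prop:roots}, and extend it to an identification of $K$ with $K'$. This identification preserves the brackets. We must show that $v_i=v'_i$ for all $i$. Call a node $i$ \emph{good} if some $f\in\FC\cap\FC'$ separates $i$ in both systems of coordinates.

Suppose that $i$ is good, and take such an $f$. The derivation $\partial_f=\{f,-\}$ of $K$ is linear over its field of constants, which contains $\FC$ and $\FC'$. By Proposition \ref{prop:coord},
\[
\partial_f\,y_{ip}=-k_i\frac{\partial f}{\partial x_{ip}}\,y_{ip},\qquad
\partial_f\,z_{ip}=k_i\frac{\partial f}{\partial x_{ip}}\,z_{ip}.
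\]
So \eqref{eq:sum} writes each of $E_i$ and $F_i$ as a sum of $v_i$ non-zero eigenvectors of $\partial_f$, with distinct eigenvalues in the field of constants. In the same way, each of $E'_i$ and $F'_i$ is a sum of $v'_i$ such eigenvectors. A vector has at most one decomposition of this kind. As $E_i,F_i$ agree with $E'_i,F'_i$ up to order and non-zero scalars, we conclude that
\[
v_i=v'_i\qquad\text{and}\qquad\Pi_i\in\CM^*\,\Pi'_i .
\]
By Lemma \ref{lem:separate}(2), all the neighbours of $i$ are then good.

Now take $j$ with $\mu_j>0$. Since $\{E_j,F_j\}$ is a non-zero multiple of $\{E'_j,F'_j\}$, Lemma \ref{lem:separate}(1) shows that $j$ is good. The diagram is connected, so every node is good.
\end{proof}

\section{The case $\mu=0$}
\label{sec:zero}

Let $G$ be simple and adjoint, and let $\kappa$ be the short dominant coroot. It is the smallest non-zero dominant element of the coroot lattice \cite{Ste}, and it is fixed by all diagram automorphisms.

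\begin{lemma}
\label{lem:zero}
Let $\lambda$ and $\lambda'$ be non-zero dominant elements of the coroot lattice. If $\Dyn(\lambda,\kappa)\simeq\Dyn(\lambda',\kappa)$, then some automorphism of the Dynkin diagram of $G$ sends $\lambda$ to $\lambda'$.
\end{lemma}

\begin{proof}
Write $\lambda-\kappa=\sum_{i\in J}m_i\alpha_i^\vee$ with $m_i>0$, and define $J'$ and $m'_i$ likewise. We are given an isomorphism of Dynkin diagrams $\tau:J\to J'$ with $m'_{\tau(i)}=m_i$ and $\kappa_{\tau(i)}=\kappa_i$. It suffices to find such a $\tau$ which extends to an automorphism of $\Delta$. We may assume that $J$ is neither empty nor all of $\Delta$. Since $\lambda$ is dominant, we have
\begin{equation}
\label{eq:boundary}
\sum_{i\in J}m_i\,|n_{il}|\leq\kappa_l\qquad\text{for all }l\notin J,
\end{equation}
and similarly for $J'$. In the rest of the proof, types and numberings refer to the coroot system, with the conventions of \cite{Bou}.

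In type $A_n$ with $n\geq2$, the label $\kappa_l$ is non-zero only for $l=1$ and $l=n$. So $J$ and $J'$ are among the intervals $[2,n-1]$, $[2,n]$ and $[1,n-1]$. If $J=[2,n-1]$, then $J'=J$ and $\tau$ extends. Otherwise, applying the diagram automorphism to $\lambda$ or $\lambda'$ if necessary, we may assume that $J=J'=[2,n]$. Then $\tau$ fixes $n$, the only node of $J$ with $\kappa_l\neq0$, so it is the identity.

In the other types, $\kappa$ is the fundamental coweight of a node $j$:
\[
\begin{array}{c|cccccccc}
\Delta&B_n&C_n\ (n\geq3)&D_n&E_6&E_7&E_8&F_4&G_2\\ \hline
j&1&2&2&2&1&8&4&1\\
\Delta\setminus\{j\}&B_{n-1}&A_1+C_{n-2}&A_1+D_{n-2}&A_5&D_6&E_7&B_3&A_1
\end{array}
\]
By \eqref{eq:boundary}, the only node outside $J$ which can be adjacent to $J$ is $j$. So $J$ is a union of components of $\Delta\setminus\{j\}$. Taking $l=j$ in \eqref{eq:boundary}, we see that $J$ is a single component, and that its node $i$ adjacent to $j$ satisfies $m_i=1$ and $n_{ij}=-1$. The same holds for $J'$.

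The diagram $\Delta\setminus\{j\}$ has distinct isomorphic components only in types $C_3$ and $D_4$. In type $C_3$, the component $\{3\}$ is excluded, because $n_{32}=-2$. In type $D_4$, the three components are permuted transitively by the diagram automorphisms. So we may assume that $J=J'$.

If $\tau(i)=i$, then $\tau$ extends by the identity outside $J$. The table shows that an automorphism of $J$ can move $i$ only for $D_4\subset D_6$ and $D_6\subset E_7$. If $\tau$ does so, then $i$ and $\tau^{-1}(i)$ are end nodes of $J$ with a common neighbour, and
\[
m_{\tau^{-1}(i)}=m'_i=1=m_i .
\]
So the transposition of these two nodes is an automorphism of $\Dyn(\lambda,\kappa)$. Composing $\tau$ with it, we return to the case $\tau(i)=i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
We prove that (1) implies (3), by induction on the height of $(\lambda,\mu)$. By Proposition \ref{prop:slices}(3), we have $\lambda=\mu$ if and only if $\lambda'=\mu'$, and then both diagrams are empty. So we may assume that both pairs are reduced. By Lemma \ref{lem:components}, we may also assume that both diagrams are connected. If $\mu\neq0$, Theorem \ref{th:nonzero} applies.

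Suppose that $\mu=0$. By Proposition \ref{prop:roots}, we may assume that $G'=G$ and $\mu'=0$. The Poisson isomorphism $\theta$ matches the symplectic leaves of $X$ and $X'$, and preserves their closure order. So it matches $X_\kappa$ with $X'_\kappa$, as these are the smallest leaves other than the base points. Hence $\Sing(\lambda,\kappa)=\Sing(\lambda',\kappa)$. By induction, $\Dyn(\lambda,\kappa)\simeq\Dyn(\lambda',\kappa)$, and Lemma \ref{lem:zero} gives $\Dyn(\lambda,0)\simeq\Dyn(\lambda',0)$.
\end{proof}

\section{Applications}
\label{sec:appl}

For $n\geq2$, the diagrams of $a_n$ and $ac_n$ have types $A_n$ and $C_n$. The diagram of $c_2$ has type $C_2$, and those of $ag_2$ and $cg_2$ have type $G_2$. So the non-equivalences of \cite[Theorem 8.1]{Jut} follow from Theorem \ref{th:main} without even looking at the labels. More generally, we can say exactly where each singularity occurs.

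\begin{corollary}
Let $(\lambda,\mu)$ be a pair with support $I$, and let $G'$ be an adjoint group. Then $\Sing(\lambda,\mu)$ is the singularity of some pair for $G'$ if and only if the Dynkin diagram of $I$ is isomorphic to a full subdiagram of that of $G'$.
\end{corollary}

\begin{proof}
The condition is necessary by Theorem \ref{th:main}. Conversely, view $I$ as a subset of $\Delta'$. Take $\mu'_i=\mu_i$ for $i\in I$, and $\mu'_i$ large for $i\notin I$. Then $\lambda'=\mu'+\sum_{i\in I}v_i\alpha_i^\vee$ is dominant, and Lemma \ref{lem:levi} applies.
\end{proof}

We now turn to nilpotent orbits. Let $\mathbf p\geq\mathbf q$ be partitions of $n$, padded with zeros to have $n$ parts. Let $\mathcal O_{\mathbf q}\subset\ov{\mathcal O}_{\mathbf p}$ be the corresponding orbits in $\mathfrak{gl}_n$. Cut the two sequences after each index $i$ such that $p_1+\dots+p_i=q_1+\dots+q_i$, and discard the pieces of length one. We call the remaining pieces $(p_a,\dots,p_b;\,q_a,\dots,q_b)$ the \emph{blocks} of $(\mathbf p,\mathbf q)$. Two blocks are \emph{similar} if one is obtained from the other by adding the same integer to all entries, possibly after reversing both sequences and changing all signs.

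\begin{corollary}
\label{cor:nilpotent}
Let $\mathbf p\geq\mathbf q$ be partitions of $n$, and let $\mathbf p'\geq\mathbf q'$ be partitions of $n'$. The singularity of $\ov{\mathcal O}_{\mathbf p}$ along $\mathcal O_{\mathbf q}$ is smoothly equivalent to that of $\ov{\mathcal O}_{\mathbf p'}$ along $\mathcal O_{\mathbf q'}$ if and only if $(\mathbf p,\mathbf q)$ and $(\mathbf p',\mathbf q')$ have the same blocks, up to order and similarity.
\end{corollary}

\begin{proof}
View the partitions as dominant coweights of $GL_n$. By Lusztig \cite{Lus}, $\ov{\mathcal O}_{\mathbf p}$ is isomorphic to an open subset of $\ov{\gr}_{\mathbf p}$, compatibly with the orbits. So the first singularity is $\Sing(\mathbf p,\mathbf q)$. Here $v_i=\sum_{k\leq i}(p_k-q_k)$, so the blocks correspond to the components of $\Dyn(\mathbf p,\mathbf q)$. The labels of a component are the successive differences of the two sequences in its block. These sequences have equal sums, so the labels determine the block up to a common shift. Flipping the component amounts to reversing the sequences and changing signs. The result now follows from Theorem \ref{th:main}.
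\end{proof}

The equivalences in Corollary \ref{cor:nilpotent} are the familiar ones. They come from the row and column removal of Kraft and Procesi \cite{KP}, from splitting into a product, and from taking complements in a rectangle; see \cite[\S9]{Hen} and \cite[\S3]{Hu}. What is new is that there are no others.

\begin{remark}
Decomposition numbers alone could not give Theorem \ref{th:main}, even for minimal degenerations. The singularities $c_3$ and $g_2$ are both rationally smooth of dimension $6$. By \cite[Theorem 5.1]{Jut}, both have decomposition number $1$ in characteristic $2$ and $0$ in all other characteristics. On the other hand, Juteau's invariants are topological, while our proof uses the complex structure. We do not know whether the homeomorphism type of the germ $(S(\lambda,\mu),o)$ already determines $\Dyn(\lambda,\mu)$.
\end{remark}

\end{document}
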